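# Steady states of interacting quantum dots at arbitrary interaction strength

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that interacting fermions in a finite sample, coupled to free leads at positive temperature, relax to a steady state that is independent of the initial preparation. No smallness is assumed on the interaction, the tunnelling, the bias or the inverse temperature. The result covers the Anderson impurity model between three-dimensional tight-binding electrodes for every $U\neq0$, even when there are bound states. It also covers every sample without dark states in the wide-band limit. Both cases follow from a general theorem that reduces asymptotic completeness at positive density to a few-body scattering property.

## 1. Introduction

Cornean, Gianesello and Zagrebnov [1] studied the *partition-free* protocol: a sample coupled to leads starts in equilibrium, and a bias is then switched on. For non-interacting fermions they proved that the time-averaged current converges to a Landauer-type value. The average is needed because bound states cause persistent oscillations. They named local interactions and the wide-band limit as open problems, and asked, for a Kohn–Sham model of the interaction, whether a steady state exists and is unique. We study this question for the exact many-body dynamics.

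**Previous results.** To my knowledge, all earlier convergence theorems for such interacting systems are perturbative.

- *Weak interaction.* Building on Botvich–Malyshev [2], steady states were constructed by Fröhlich–Merkli–Ueltschi [3] and Jakšić–Ogata–Pillet [4]. The best result in the setting of [1] is due to Cornean–Moldoveanu–Pillet [5]. It treats both the partitioned and the partition-free protocol, assuming a small interaction and a dispersive one-body Hamiltonian without bound states.
- *Weak coupling to the reservoirs.* Jakšić–Pillet [6] and Merkli–Mück–Sigal [7] treat finite systems at small coupling under a Fermi golden rule condition.

Cornean and Marcelli [8], who treat weak Hartree–Fock interactions, describe strong interaction and interaction in the presence of bound states as "two widely open problems". Approximations disagree on the answer. For the Anderson model, mean-field theories give several steady states, while the second Born and GW approximations give one [9].

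**What is new.** Theorem 1 proves existence, uniqueness and mixing of the steady state with no small parameter, under a few-body hypothesis. Theorem 2 verifies this hypothesis for the Anderson model for every $U\ne0$, with no assumption on bound states. Theorem 3 verifies it for general samples whose leads have unbounded bands. Corollary 4 shows that the partition-free current converges without time averaging.

**What is not covered.** I obtain no rate of convergence and no result at zero temperature. The decay condition (D) below fails for a one-dimensional chain contacted at a single site, which is the geometry of [1, 5]. Strong interaction in that geometry remains open.

**Method.** We construct a finite pattern of incoming particles and holes that erases the sample's memory. At positive temperature the state of the leads is, up to a small error in norm, a mixture of states each of which contains this pattern somewhere. Hence the memory is erased.

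The scattering framework is Ruelle's [10]. The link between resetting inputs and asymptotic completeness, and the use of both time directions, come from work on quantum Markov chains [11, 12]. Rare resetting events also appear in classical mechanics [13]. Lemma 6 uses the asymptotic vacua of [14]. Lemma 10 uses retarded products [15], in the spirit of Aks's theorem that scattering implies production [16].

## 2. Results

### 2.1 The general theorem

Let $\mathfrak h=\mathfrak s\oplus\mathfrak r$, where $\dim\mathfrak s<\infty$ and $\mathfrak r=L^2(\mathbb R;\mathfrak k)$ with $\mathfrak k$ separable. The free group $S_t=e^{ith_0}$ is the identity on $\mathfrak s$, and $(S_tf)(x)=f(x-t)$ on $\mathfrak r$. After Fourier transformation, $h_0$ acts on $\mathfrak r$ as multiplication by the energy $E$. Put $\mathfrak r_\pm=L^2(\mathbb R_\pm;\mathfrak k)$. The variable $x$ is an arrival time, so $\mathfrak r_+$ consists of the incoming modes.

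Let $\mathcal A=\mathrm{CAR}(\mathfrak h)$ and $\mathcal R=\mathrm{CAR}(\mathfrak r)$, with $\{a(f),a^*(g)\}=\langle f,g\rangle$. The corresponding Fock spaces are $\mathcal F$ and $\mathcal F_{\mathfrak r}$, with vacuum $\Omega$. We write $\theta$ for the parity automorphism and $[\cdot,\cdot\}$ for the graded commutator. *Homogeneous* means even or odd.

Let $V$ be a self-adjoint, particle-number-conserving polynomial in finitely many operators $a(g_j),a^*(g_j)$, with $g_j\in\mathfrak h$ and $V\Omega=0$. Assume that the $\mathfrak r$-components of the $g_j$ satisfy

$$\int_0^\infty r(t)\,dt<\infty,\qquad r(t)=\sum_j\|1_{|x|>t}\,g_j\|. \tag{D}$$

This holds if their Fourier transforms lie in the Sobolev space $H^s$ for some $s>1$.

Put $H_0=d\Gamma(h_0)$ and $H=H_0+V$. Let $\tau_0^t$ and $\tau^t$ be the Heisenberg dynamics on $\mathcal A$. Let $\mathcal H_b\ni\Omega$ be the closed span of the eigenvectors of $H$ in $\mathcal F$. We show in Sections 3 and 4 that $\dim\mathcal H_b<\infty$, that the norm limits

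$$\alpha_\pm(C)=\lim_{t\to\pm\infty}\tau^t\tau_0^{-t}(C),\qquad C\in\mathcal R,$$

exist, and that

$$W_\pm(C\Omega\otimes\Psi)=\alpha_\pm(C)\Psi$$

defines unitaries $W_\pm:\mathcal F_{\mathfrak r}\otimes\mathcal H_b\to\mathcal F$. Write $a_\pm(f)=\alpha_\pm(a(f))$ and $\mathcal L_\pm=W_\pm(\mathcal F_{\mathfrak r}\otimes\Omega)$.

The few-body hypothesis says that a suitable beam ionizes all bound states, in either time direction.

> **(I)** For each $\delta>0$ and each sign, there is a unit vector $\xi\in\mathcal F_{\mathfrak r}$ of definite particle number such that $\operatorname{dist}(W_\mp(\xi\otimes\Psi),\mathcal L_\pm)\le\delta\|\Psi\|$ for all $\Psi\in\mathcal H_b$.

If $\mathcal H_b=\mathbb C\Omega$, then (I) holds with $\xi=\Omega$.

Let $0\le\rho\le1$ be an operator on $\mathfrak r$ that commutes with $S_t$ and has $\ker\rho=\ker(1-\rho)=0$. The main example is a direct sum of Fermi functions

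$$f_j(E)=(1+e^{\beta_j(E-\mu_j)})^{-1},\qquad 0<\beta_j<\infty.$$

Let $\omega$ be the gauge-invariant quasi-free state with density $\frac12\oplus\rho$. Let $(\mathcal H_\omega,\pi,\Omega_\omega)$ be its GNS triple, and let $e^{itL}$ implement $\tau_0^t$, with $L\Omega_\omega=0$.

Call a state on $\mathcal A$ *admissible* if its restriction to $\mathrm{CAR}(\mathfrak r_+)$ is given by a density matrix on $\mathcal H_\omega$. Nothing is required of the sample or the outgoing modes.

**Theorem 1.** *Assume (D) and (I).*

*(a) For every $A\in\mathcal A$ the strong limit $\gamma(A)=\lim_{t\to\infty}\pi(\tau_0^{-t}\tau^t(A))$ exists. The map $\gamma$ is a $*$-homomorphism with $\pi(\mathcal R)\subset\gamma(\mathcal A)\subset\pi(\mathcal R)''$ and $\gamma(\tau^tA)=e^{itL}\gamma(A)e^{-itL}$.*

*(b) For every admissible state $\nu$ and every $A\in\mathcal A$,*
$$\lim_{t\to\infty}\nu(\tau^t(A))=\omega_+(A):=\langle\Omega_\omega,\gamma(A)\Omega_\omega\rangle .$$

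*(c) The generator of $\tau$ in the GNS representation of $\omega_+$ is unitarily equivalent to that of the free leads. Its spectrum is absolutely continuous apart from a simple eigenvalue $0$.*

### 2.2 Models

The sample Hamiltonian $H_S\in\mathrm{CAR}(\mathfrak s)$ is any self-adjoint, number-conserving operator with $H_S\Omega=0$. There are finitely many leads. Lead $j$ has a one-body Hamiltonian $h_j$ with purely absolutely continuous spectrum, which includes its bias $v_j$. Given contact vectors $\chi_j\ne0$ in the leads and $\phi_j\in\mathfrak s$, put

$$H=\sum_jd\Gamma(h_j)+H_S+\sum_j\big(a^*(\chi_j)a(\phi_j)+a^*(\phi_j)a(\chi_j)\big). \tag{1}$$

Let $p_j$ be the spectral density of $\chi_j$, and let $\Gamma_j=2\pi p_j$. Call the contact *regular* if $\sqrt{p_j}\in H^s(\mathbb R)$ for some $s>1$. Section 8 shows that **a surface site of the tight-binding half-space $\mathbb N\times\mathbb Z^{D-1}$, $D\ge3$, is a regular contact**.

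By the spectral theorem, lead $j$ embeds as a reducing subspace of $L^2(\mathbb R,dE;\mathfrak k_j)$, with $\chi_j$ mapped to $\sqrt{p_j}$ times a fixed unit vector. The added modes are decoupled, and normal states extend to normal states of the enlarged system. So regular contacts fit Section 2.1 and satisfy (D).

In the *Anderson model*, $\mathfrak s=\mathbb C^2$ and

$$H_S=\epsilon_d(n_\uparrow+n_\downarrow)+Un_\uparrow n_\downarrow,\qquad n_\sigma=d_\sigma^*d_\sigma .$$

Each lead has two identical spin copies, and the copy $\sigma$ couples to $d_\sigma$.

**Theorem 2.** *The Anderson model with regular contacts satisfies (I) for every $\epsilon_d\in\mathbb R$ and every $U\neq0$. Hence Theorem 1 applies, for all biases, positive temperatures and chemical potentials.*

The restriction $U\ne0$ is necessary, since at $U=0$ the occupation of a one-body bound state is conserved.

For a general sample, a *dark state* is an eigenvector of $H_S$, orthogonal to $\Omega$, that is annihilated by every $a(\phi_j)$.

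**Theorem 3.** *Suppose there is no dark state. Suppose also that either the leads are wide-band (Section 6), or the contacts are regular with $\Gamma_j(E)>0$ for all $E\in\mathbb R$. Then (D) holds and $\mathcal H_b=\mathbb C\Omega$, so Theorem 1 applies.*

**Examples.** Let $H_S=d\Gamma(h_S)+F$, where $F$ is any real function of the occupation numbers. If an eigenvector $\Psi$ satisfies $a_x\Psi=0$, then $a_xF\Psi=0$, and so

$$0=a_xH_S\Psi=\sum_y(h_S)_{xy}a_y\Psi .$$

Thus if a site and all but one of its neighbours are empty, the last neighbour is empty too. It follows that a nearest-neighbour chain contacted at one end has no dark state. Neither does a rectangle with a lead at each site of one side, in any magnetic field. With spin, both spin components must be contacted. In particular, Theorem 3 covers Hubbard chains at every interaction strength.

**Corollary 4.** *In the models of Theorems 2 and 3, start from the $(\beta,\mu)$-equilibrium state of the coupled, interacting, unbiased system. Switch on the biases $v_j$ with any bounded, piecewise continuous profile during a finite time.*

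*Then the state converges to the state $\omega_+$ with $\beta_j=\beta$ and $\mu_j=\mu+v_j$. The same limit is reached from decoupled thermal leads with these parameters and any state of the sample. At zero bias, every admissible state returns to equilibrium.*

*In the Anderson model with regular contacts, the current out of lead $j$ converges to the Meir–Wingreen value [17]*
$$I_j=\sum_\sigma\int\Gamma_j(E)\big(f_j(E)A_\sigma(E)-A_\sigma^<(E)\big)\,dE,$$
*where*
$$\omega_+(\{d_\sigma^*,\tau^t d_\sigma\})=\int e^{-itE}A_\sigma(E)\,dE,\qquad \omega_+(d_\sigma^*\,\tau^td_\sigma)=\int e^{-itE}A^<_\sigma(E)\,dE .$$

## 3. Finite memory

Put $V(t)=\tau_0^t(V)$ and $G_t=e^{itH_0}e^{-itH}$. Then $G_t$ is an even unitary in $\mathcal A$, and

$$i\partial_tG_t=V(t)G_t,\qquad \tau^t(A)=G_t^*\tau_0^t(A)G_t .$$

Fix a formally self-adjoint, number-conserving polynomial expression for $V$. For a projection $q$ on $\mathfrak h$, let $V^q(t)$ be $V(t)$ with each $S_tg_j$ replaced by $(1-q)S_tg_j$. Since $\|a(f)\|=\|f\|$, there is a constant $c$ such that

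$$\|[V(t),a(f)]\|\le c\sum_j|\langle f,S_tg_j\rangle|, \tag{2}$$

$$\|V(t)-V^q(t)\|+\|[V(t),d\Gamma(q)]\|\le c\sum_j\|qS_tg_j\|. \tag{3}$$

For compactly supported $f\in\mathfrak r$, the bound (2) is integrable in $t$ by (D). By Cook's argument and density, $\alpha_\pm(C)=\lim G_t^*CG_t$ exists for all $C\in\mathcal R$. These maps are isometric $*$-homomorphisms. They commute with gauge transformations and satisfy $\tau^t\alpha_\pm=\alpha_\pm\tau_0^t$.

For homogeneous $C\in\mathcal R$ and $X\in\mathcal A$,

$$\lim_{u\to+\infty}\big\|[\alpha_+(C),\tau^u(X)\}\big\|=0. \tag{4}$$

Indeed, $\tau^{-u}\alpha_+(C)-\tau_0^{-u}(C)\to0$, and $[\tau_0^{-u}(C),X\}\to0$ because $S_{-u}\to0$ weakly on $\mathfrak r$.

Let $\mathfrak m\subset\mathfrak h$ be finite-dimensional, with Majorana generators $c_i$ and ordered monomials $e_I$. Every $X\in\mathcal A$ has the expansion

$$X=\sum_I\mathbb E_{\mathfrak m}(Xe_I^*)\,e_I. \tag{5}$$

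Here $\mathbb E_{\mathfrak m}$ is the composition of the maps $X\mapsto\frac12(X+c_i\theta(X)c_i)$, each of which deletes the terms containing $c_i$. It is a contractive conditional expectation onto $\mathrm{CAR}(\mathfrak m^\perp)$.

**Lemma 5.** *For each $\varepsilon>0$ there are homogeneous unitaries $X_1,\dots,X_m\in\mathcal A$ with the following property. For every $A$ with $\|A\|\le1$ and all large $s$, there are $B_i\in\mathcal R$ with $\|B_i\|\le1$ and*
$$\Big\|\tau^s(A)-\sum_{i=1}^m\alpha_-(B_i)X_i\Big\|\le\varepsilon .$$

*Proof.* Choose finite-dimensional subspaces $\mathfrak m_\pm\subset\mathfrak r_\pm$, and let $q_\pm$ project onto $\mathfrak r_\pm\ominus\mathfrak m_\pm$. By (D) and dominated convergence we can arrange that

$$c\sum_j\int_0^\infty\big(\|q_-S_tg_j\|+\|q_+S_{-t}g_j\|\big)\,dt\le\varepsilon/5 .$$

Put $\mathfrak m=\mathfrak m_-\oplus\mathfrak s\oplus\mathfrak m_+$ and $\mathfrak f=\operatorname{ran}q_+$. Let $\widetilde G_t$ be the propagator with $\widetilde G_0=1$, generated by $V^{q_-}(t)$ for $t>0$ and by $V^{q_+}(t)$ for $t<0$.

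By (3) and Duhamel's formula, $\|G_t-\widetilde G_t\|\le\varepsilon/5$ for all $t$. For the same reason, the even unitary $Y=\lim_{t\to-\infty}\widetilde G_t^*G_t$ exists and $\|Y-1\|\le\varepsilon/5$. For $t<0$, the operator $\widetilde G_t$ is even and involves no mode of $\mathfrak f$, so it commutes with $\mathrm{CAR}(\mathfrak f)$. Hence

$$\alpha_-(C)=Y^*CY\qquad\text{for } C\in\mathrm{CAR}(\mathfrak f). \tag{6}$$

Choose $A_0$ in the unit ball of some $\mathrm{CAR}(\mathfrak s\oplus L^2([-R,R];\mathfrak k))$ with $\|A-A_0\|\le\varepsilon/5$. For $s\ge R$,

$$B:=\widetilde G_s^*\tau_0^s(A_0)\widetilde G_s\in\mathrm{CAR}(\mathfrak m\oplus\mathfrak f),\qquad\|\tau^s(A)-B\|\le3\varepsilon/5. \tag{7}$$

By (5), $B=\sum_IB_Ie_I$ with each $B_I$ in the unit ball of $\mathrm{CAR}(\mathfrak f)$. By (6), $Y^*BY=\sum_I\alpha_-(B_I)\,Y^*e_IY$. Since $\|B-Y^*BY\|\le2\varepsilon/5$, the unitaries $X_I=Y^*e_IY$ have the required property. ∎

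## 4. States with no incoming particles

**Lemma 6.** *For either sign, $\mathcal H_b=\{\Psi\in\mathcal F:a_\pm(f)\Psi=0\text{ for all }f\in\mathfrak r\}$. This space is finite-dimensional, and $W_\pm$ is unitary.*

*Proof.* We treat the minus sign. The other follows on replacing $H$ by $-H$ and $x$ by $-x$.

Let $\mathcal K$ be the joint kernel of the $a_-(f)$. It is invariant under $e^{itH}$ and gauge transformations. It contains every eigenvector $\Psi$, since

$$\|a_-(f)\Psi\|=\lim_{t\to-\infty}\|a(S_{-t}f)\Psi\|=0 .$$

Normal ordering shows that $W_-$ is an isometry on $\mathcal F_{\mathfrak r}\otimes\mathcal K$. The orthogonal complement of its range is gauge invariant and invariant under the $a_-(f)$, which lower the particle number. If this complement were nonzero, its lowest particle-number sector would lie in $\mathcal K$, which is impossible. So $W_-$ is onto.

It remains to show that $\dim\mathcal K<\infty$, since $\mathcal K$ is then spanned by eigenvectors. Apply Lemma 5 with $\varepsilon=1/4$. Choose a finite-dimensional $\mathcal G\subset\mathcal K$ such that $\mathcal N=W_-(\mathcal F_{\mathfrak r}\otimes\mathcal G)$ satisfies

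$$\sum_i\operatorname{dist}(X_i\Omega,\mathcal N)\le1/4 .$$

The space $\mathcal N$ is invariant under $\alpha_-(\mathcal R)$. Any unit vector $\Psi\in\mathcal K$ is within $1/4$ of some $A\Omega$ with $\|A\|\le1$. Since $e^{isH}A\Omega=\tau^s(A)\Omega$, we get $\operatorname{dist}(e^{isH}\Psi,\mathcal N)\le3/4$ for large $s$.

Because $e^{isH}\Psi\in\mathcal K$, its projection onto $\mathcal G$ then has squared norm at least $7/16$. Applying this to $n$ orthonormal vectors of $\mathcal K$ gives $7n/16\le\dim\mathcal G$. ∎

Let $\Pi$ be the projection onto $\mathcal H_b$. Fix an orthonormal basis $(f_i)$ of $\mathfrak r$, and let $P_k=\prod_{i\le k}a(f_i)a^*(f_i)\in\mathcal R$. This is the projection onto the event that the first $k$ modes are empty.

**Lemma 7.** *Let $\varphi$ be a state on $\mathcal A$ with $\varphi(a_-^*(f)a_-(f))=0$ for all $f$. Then $\varphi$ is given by a density matrix on $\mathcal H_b$. Consequently, for every $X\in\mathcal A$,*
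$$\lim_{k\to\infty}\|X\alpha_-(P_k)\|\le\|X\Pi\| .$$

*Proof.* By (2), for $f\in\mathfrak r$,

$$\varphi(a^*(f)a(f))^{1/2}\le\|a(f)-a_-(f)\|\le c\sum_j\int_0^\infty|\langle f,S_{-t}g_j\rangle|\,dt .$$

Sum the squares over an orthonormal basis of $\mathfrak r_+$ and use Minkowski's inequality. The expected number of particles in $\mathfrak s\oplus\mathfrak r_+$ is then at most $c_1=\dim\mathfrak s+(c\int r)^2$. The same bound holds for $\psi=\varphi\circ\tau^{-T}$, which satisfies the same hypothesis.

Let $q$ project onto $\mathfrak s\oplus\mathfrak r_+$. Take finite-rank projections $q_k\uparrow q$ and put $N_k=d\Gamma(q_k)\in\mathcal A$. For $T>0$,

$$\varphi(\tau_0^{-T}N_k)=\psi(G_T^*N_kG_T)\le c_1+\int_0^T\|[V(t),N_k]\|\,dt .$$

As $k\to\infty$, the commutator converges boundedly in norm to $[V(t),d\Gamma(q)]$. By number conservation this equals $-[V(t),d\Gamma(1-q)]$, whose norm is at most $c\,r(t)$ by (3). So the expected number of particles of $\varphi$ in $\mathfrak s\oplus L^2((-T,\infty);\mathfrak k)$ is bounded uniformly in $T$. Thus $\varphi$ has finite expected total particle number.

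Such a state is Fock-normal. To see this, fix a basis of $\mathfrak h$ and let $Q_k$ be the projection, in the GNS representation of $\varphi$, onto the event that all modes beyond the $k$-th are empty. Then $\varphi(Q_k)\to1$, so the Fock-normal functionals $\varphi(Q_k\cdot Q_k)$ converge to $\varphi$ in norm. By Lemma 6, the density matrix of $\varphi$ is supported in $\mathcal H_b$.

For the last claim, choose states $\varphi_k$ with $\varphi_k(\alpha_-(P_k))=1$ and $\varphi_k(X^*X)=\|X\alpha_-(P_k)\|^2$. These numbers decrease in $k$. Any weak-$*$ limit point $\varphi$ satisfies the hypothesis, so their limit is $\varphi(X^*X)\le\|X\Pi\|^2$. ∎

## 5. Proof of Theorem 1

### 5.1 A resetting input

Unit vectors of $\mathcal F_{\mathfrak r}$ can be approximated by unit vectors $\xi$ involving finitely many modes, preserving a definite particle number if there is one. Such a $\xi$ equals $K\Omega$ for a unitary $K\in\mathcal R$. It also equals $Z\Omega$, where $Z=|\xi\rangle\langle\Omega|$ is taken in the matrix algebra of those modes. Here $\|Z\|=1$, and $Z$ is homogeneous if $\xi$ has definite particle number.

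**Proposition 8.** *For each $\varepsilon>0$ there is $K\in\mathcal R$, with $K^*K$ a nonzero projection, that has the following property. For every $A$ with $\|A\|\le1$ and all large $s$, there is $C_s\in\mathcal R$ with*
$$\big\|\big(\tau^s(A)-\alpha_-(C_s)\big)\alpha_-(K)\big\|\le2\varepsilon .$$

*Proof.* Take $X_1,\dots,X_m$ from Lemma 5. Fix $\delta>0$ with $12\delta\sqrt{\dim\mathcal H_b}<\varepsilon/m$.

*Step 1: approximation on the vacuum.* By Lemma 6, each $X_i\Omega$ is within $\delta$ of a finite sum $\sum_l\alpha_-(C_{il})\Psi_{il}$, with $C_{il}$ homogeneous and $\Psi_{il}\in\mathcal H_b$.

Choose $0<\delta'\le\delta/3$ such that $\delta'\sum_l\|C_{il}\|\|\Psi_{il}\|\le\delta$ for all $i$. By (I), there is a homogeneous $Z\in\mathcal R$ with $\|Z\|=\|Z\Omega\|=1$ and

$$\operatorname{dist}(\alpha_+(Z)\Psi,\mathcal L_-)\le\delta'\|\Psi\|\qquad\text{for }\Psi\in\mathcal H_b .$$

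Use (4) to move $\alpha_+(Z)$ to the left of $\tau^u(X_i)$, insert the expansion of $X_i\Omega$, and use (4) again. As $u\to\infty$ this gives

$$\Big\|\tau^u(X_i)\alpha_+(Z)\Omega-\sum_l\pm\,\alpha_-(\tau_0^uC_{il})\,\alpha_+(Z)e^{iuH}\Psi_{il}\Big\|\le\delta+o(1).$$

The space $\mathcal L_-$ is invariant under $\alpha_-(\mathcal R)$. So for a large fixed $u$, each $\tau^u(X_i)\alpha_+(Z)\Omega$ is within $3\delta$ of $\mathcal L_-$.

The vector $\alpha_+(Z)\Omega$ is within $\delta$ of $\alpha_-(K_1)\Omega$ for some unitary $K_1\in\mathcal R$. Since $\alpha_-(\mathcal RK_1)\Omega$ is dense in $\mathcal L_-$, there are $C_i\in\mathcal R$ such that

$$\Delta_i:=\big(\tau^u(X_i)-\alpha_-(C_i)\big)\alpha_-(K_1)\quad\text{satisfies}\quad\|\Delta_i\Omega\|\le5\delta .$$

*Step 2: approximation on all bound states.* Let $(\Phi_j)$ be an orthonormal basis of $\mathcal H_b$. By (I) with the other sign, there are unitaries $K_0,D_j\in\mathcal R$ with

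$$\|\alpha_-(K_0)\Phi_j-\alpha_+(D_j)\Omega\|\le\delta/(1+\max_i\|\Delta_i\|).$$

Apply (4) to the even and odd parts of $\Delta_i$. As $v\to\infty$,

$$\tau^v(\Delta_i)\alpha_+(D_j)\Omega=\alpha_+(D_j)e^{ivH}\Delta_i^{\rm ev}\Omega+\alpha_+(\theta D_j)e^{ivH}\Delta_i^{\rm odd}\Omega+o(1).$$

The right side has norm at most $10\delta+o(1)$. So for a large fixed $v$ we have $\|\tau^v(\Delta_i)\alpha_-(K_0)\Phi_j\|\le12\delta$ for all $i,j$. Put $w=u+v$, $C_i'=\tau_0^v(C_i)$ and $K_2=\tau_0^v(K_1)K_0$. Then

$$\big\|\big(\tau^w(X_i)-\alpha_-(C_i')\big)\alpha_-(K_2)\Pi\big\|<\varepsilon/m .$$

*Step 3: approximation in norm.* By Lemma 7, this inequality still holds with $\Pi$ replaced by $\alpha_-(P_k)$, for some large $k$. Put $K=K_2P_k$, so that $K^*K=P_k$. Apply $\tau^w$ to the estimate of Lemma 5 at time $s-w$. The claim follows with $C_s=\sum_i\tau_0^w(B_i)C_i'$. ∎

### 5.2 The thermal state contains the input

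We use two standard facts about the Araki–Wyss representation [18].

First, since $\rho$ and $1-\rho$ are injective, $\Omega_\omega$ is cyclic for $\pi(\mathcal A)'$. This is the only place where positive temperature enters. It implies that $\omega$ is faithful, and that the functionals $\langle y\Omega_\omega,\cdot\,y\Omega_\omega\rangle$ with $y\in\pi(\mathcal A)'$ span a norm-dense set of normal functionals.

Second, on $\mathcal H_{\mathfrak r}=\overline{\pi(\mathcal R)\Omega_\omega}$, the spectrum of $L$ is absolutely continuous apart from the simple eigenvalue $0$. Hence for $X\in\pi(\mathcal R)''$ and $y\in\pi(\mathcal A)'$, as $t\to\infty$,

$$\langle y\Omega_\omega,e^{itL}Xe^{-itL}y\Omega_\omega\rangle=\langle y^*y\Omega_\omega,e^{itL}X\Omega_\omega\rangle\longrightarrow\|y\Omega_\omega\|^2\langle\Omega_\omega,X\Omega_\omega\rangle . \tag{8}$$

**Lemma 9.** *Let $0\ne K\in\mathcal R$ and $\eta=\omega(K^*\cdot K)/\omega(K^*K)$. For every $s_0$, the state $\omega$ lies in the norm-closed convex hull of $\{\eta\circ\tau_0^s:s\ge s_0\}$.*

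*Proof.* By (8) and density, $\eta\circ\tau_0^s\to\omega$ weakly in the predual of $\pi(\mathcal R)''$. Mazur's theorem gives convex combinations that converge in norm on $\mathcal R$. All these states are invariant under the contraction $\mathbb E_{\mathfrak s}:\mathcal A\to\mathcal R$, so the convergence also holds in norm on $\mathcal A$. ∎

### 5.3 Conclusion

**Part (a).** Write $\gamma_t=\tau_0^{-t}\tau^t$. Then $\gamma_t\tau^s=\tau_0^s\gamma_{t+s}$, and $\gamma_t(\alpha_-(C))\to C$ in norm as $t\to\infty$.

Fix $A$ with $\|A\|\le1$, fix $\varepsilon>0$, and take $K$ from Proposition 8. Applying $\gamma_t$ to its estimate gives, for every large $s$,

$$\limsup_{t\to\infty}\|(\tau_0^s\gamma_t(A)-C_s)K\|\le2\varepsilon .$$

Applying $\mathbb E_{\mathfrak s}$ gives the same bound with $\mathbb E_{\mathfrak s}\gamma_t(A)$ in place of $\gamma_t(A)$. So $D_{t,t'}=\gamma_t(A)-\mathbb E_{\mathfrak s}\gamma_{t'}(A)$ satisfies

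$$\limsup_{t,t'\to\infty}\|\tau_0^s(D_{t,t'})K\|\le4\varepsilon .$$

Since $K^*K$ is a projection, $\eta(X^*X)\le\|XK\|^2$ for all $X$. Thus, for every large $s$,

$$\limsup_{t,t'\to\infty}\ \eta\circ\tau_0^s(D_{t,t'}^*D_{t,t'})\le16\varepsilon^2 .$$

By Lemma 9, a finite convex combination of these states is within $\varepsilon^2$ of $\omega$. As $\|D_{t,t'}\|\le2$, we obtain

$$\limsup_{t,t'\to\infty}\|\pi(D_{t,t'})\Omega_\omega\|^2\le20\varepsilon^2 .$$

Since $\varepsilon$ is arbitrary, $\pi(\gamma_tA)\Omega_\omega$ and $\pi(\mathbb E_{\mathfrak s}\gamma_tA)\Omega_\omega$ converge to the same vector. Both operator families are bounded, and $\Omega_\omega$ is cyclic for the commutant. So they converge strongly to a common limit $\gamma(A)\in\pi(\mathcal R)''$.

A pointwise strong limit of $*$-homomorphisms is a $*$-homomorphism. The identities at the start of the proof give the intertwining relation and $\gamma\circ\alpha_-=\pi|_{\mathcal R}$.

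**Part (c).** By (a), $(\mathcal H_{\mathfrak r},\gamma,\Omega_\omega)$ is the GNS triple of $\omega_+$, and $e^{itL}$ implements $\tau^t$ there.

**Part (b).** For $y\in\pi(\mathcal A)'$, part (a) and (8) give

$$\langle y\Omega_\omega,\pi(\tau^tA)y\Omega_\omega\rangle=\langle y^*y\Omega_\omega,e^{itL}\pi(\gamma_tA)\Omega_\omega\rangle\longrightarrow\|y\Omega_\omega\|^2\omega_+(A).$$

By density, (b) holds for every $\pi$-normal state.

Now let $\nu$ be admissible. By (7), for large $t$ the operator $\tau^t(A)$ is within $\varepsilon$ of $\mathcal D=\mathrm{CAR}(\mathfrak n\oplus\mathfrak r_+)$, where $\mathfrak n=\mathfrak m_-\oplus\mathfrak s$ is finite-dimensional. By (5),

$$\nu(B)=\sum_I\nu\big(\mathbb E_{\mathfrak n}(Be_I^*)e_I\big)\qquad\text{for }B\in\mathcal D .$$

The map $\mathbb E_{\mathfrak n}$ is $\pi$-normal because $\theta$ is unitarily implemented. Each functional $C\mapsto\nu(Ce_I)$ is $\pi$-normal on $\mathrm{CAR}(\mathfrak r_+)$, because $|\nu(Ce_I)|^2\le\nu(CC^*)$. So $\nu$ agrees on $\mathcal D$ with a state given by a density matrix on $\mathcal H_\omega$. Therefore $\limsup_t|\nu(\tau^tA)-\omega_+(A)|\le2\varepsilon$ for every $\varepsilon>0$. ∎

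## 6. Proof of Theorem 3

### Regular contacts

Suppose that

$$V=H_S+\sum_\sigma\big(a^*(g_\sigma)d_\sigma+d_\sigma^*a(g_\sigma)\big),$$

where $d_\sigma=a(\phi_\sigma)$, $g_\sigma\in\mathfrak r_\sigma$, and $\mathfrak r=\bigoplus_\sigma\mathfrak r_\sigma$ is an $S_t$-invariant decomposition. For (1), the index $\sigma$ labels the leads. For the Anderson model we let it label spin, and combine all leads of one spin.

Write $d_\sigma(t)=\tau^t(d_\sigma)$. For $f\in\mathfrak r_\sigma$ put $k_f(t)=\langle f,S_tg_\sigma\rangle$. Then $\partial_t\tau^t(a(S_{-t}f))=-ik_f(t)d_\sigma(t)$. So whenever $k_f\in L^1$,

$$a_\pm(f)=\tau^s(a(S_{-s}f))-i\int_s^{\pm\infty}k_f(t)d_\sigma(t)\,dt . \tag{9}$$

This applies to all compactly supported $f$. If $\hat g_\sigma$ has no zero on an open interval $J$, it also applies to $\hat f=\bar\varphi\,\hat g_\sigma/|\hat g_\sigma|^2$ with $\varphi\in C_c^\infty(J)$. For this choice,

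$$k_f(t)=\int\varphi(E)e^{itE}\,dE . \tag{10}$$

Let $N_\sigma$ denote the number of particles in $\mathfrak r_\sigma\oplus\mathbb C\phi_\sigma$. If $\Psi$ is an eigenvector of $H$, then (9) with $s=0$ and Lemma 6 show that

$$d_\sigma\Psi=0\quad\Longrightarrow\quad N_\sigma\Psi=0 . \tag{11}$$

Now suppose that no $\hat g_\sigma$ has a zero, and let $H\Psi=\lambda\Psi$. By (9) and (10),

$$0=(a_+(f)-a_-(f))\Psi=-2\pi i\,\varphi(\lambda-H)d_\sigma\Psi\qquad\text{for all }\varphi\in C_c^\infty(\mathbb R).$$

Hence $d_\sigma\Psi=0$ for all $\sigma$, and by (11) the leads are empty. So $\Psi$ is an eigenvector of $H_S$ annihilated by all $d_\sigma$. Since there is no dark state, $\Psi\in\mathbb C\Omega$.

### Wide-band leads

Let there be $\ell$ leads, and let $w:\mathbb C^\ell\to\mathfrak s$ have columns $\phi_j$. The wide-band one-body Hamiltonian on $\mathfrak s\oplus L^2(\mathbb R;\mathbb C^\ell)$ is

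$$h(u,\psi)=\Big(\tfrac12w\big(\psi(0+)+\psi(0-)\big),\ i\psi'\Big).$$

Its domain consists of the pairs with $\psi\in H^1(\mathbb R\setminus\{0\})$ and $\psi(0-)=\psi(0+)-iw^*u$. The many-body Hamiltonian is $H=d\Gamma(h)+H_S$.

Under $e^{-ith}$, waves move to the left at unit speed, and

$$\dot u=-\tfrac12ww^*u-iw\psi(0+)=\tfrac12ww^*u-iw\psi(0-).$$

The subspace $\mathfrak s_0=\ker w^*$ is fixed. On its orthogonal complement, map a state to its incoming signal, that is, to the function whose value at $x$ is $\psi(0+)$ at time $x$.

For compactly supported data in this complement, $u$ decays exponentially as $t\to-\infty$, so conservation of norm makes this map an isometry. It is the identity on $\mathfrak r_+$ and intertwines $e^{ith}$ with $S_t$, so it is unitary. It sends $u\in\operatorname{ran}w$ to $iw^*e^{xww^*/2}u\,1_{x<0}$.

In this representation the model has the form of Section 2.1, with finite part $\mathfrak s_0$ and $V=H_S$. The vectors in $V$ decay exponentially, so (D) holds.

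To find the eigenvectors $\Psi$ of $H$, return to the original representation. For $f$ supported in $x>0$ and $t\ge0$ we have $\tau^t(a(f))=a(S_tf)$. Hence $\|a(f)\Psi\|=\|a(S_tf)\Psi\|\to0$. The same argument applies to $x<0$ with $t\le0$. So the leads are empty.

For $F=(0,\psi)$ with $\psi\in C_c^\infty$, we therefore have $\tau^t(a(F))\Psi=0$ for all $t$. Differentiating at $t=0$ gives $a(w\psi(0))\Psi=0$. Thus $\Psi$ lies in the Fock space of $\mathfrak s_0$, where $H$ acts as $H_S$. Since there is no dark state, $\Psi\in\mathbb C\Omega$. ∎

## 7. Proof of Theorem 2

We show that spin-polarized beams ionize every bound state. They never fill an empty dot, because electrons of equal spin do not interact.

### 7.1 Interaction forces emission

**Lemma 10.** *Let $U\ne0$, and let $\Phi,\Psi$ be eigenvectors of $H$. Suppose that*
$$a_+(f)\alpha_-(C)\Psi\perp W_-(\mathcal F_{\mathfrak r}\otimes\Phi)\qquad\text{for all }f\in\mathfrak r_\uparrow,\ C\in\mathrm{CAR}(\mathfrak r_\downarrow).$$
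*Then $d_\uparrow\Psi\perp W_-(\mathcal F_{\mathfrak r}\otimes\Phi)$.*

*Proof.* *Step 1: retarded products.* A *letter* $y$ is one of $d_\uparrow,d_\downarrow,d_\downarrow^*$, and $y(t)=\tau^t(y)$. To the letter $d_\sigma$ we attach a field $b=a_-(f)$, with $f\in\mathfrak r_\sigma$ and $k_f\in L^1$, and the function $\kappa=ik_f$. To $d_\downarrow^*$ we attach the adjoint field and the conjugate function.

The first term on the right of (9) anticommutes with every letter $z$ at time $s$. Hence

$$\{b,z(s)\}=\int_{-\infty}^s\kappa(t)\{y(t),z(s)\}\,dt . \tag{12}$$

Write $\mathrm{ad}_YX=[Y,X\}$. For a word $\mathbf w=(y_1,\dots,y_k)$ and distinct times $t_i<t_0$, let $\varsigma$ be the permutation with $t_{\varsigma1}>\dots>t_{\varsigma k}$. Put

$$Q_{\mathbf w}(t_0;\mathbf t)=\operatorname{sgn}(\varsigma)\,\mathrm{ad}_{y_{\varsigma k}(t_{\varsigma k})}\cdots\mathrm{ad}_{y_{\varsigma1}(t_{\varsigma1})}d_\uparrow(t_0).$$

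We claim that

$$\mathrm{ad}_{b_k}\cdots\mathrm{ad}_{b_1}d_\uparrow(t_0)=\int_{t_i<t_0}\prod_i\kappa_i(t_i)\,Q_{\mathbf w}(t_0;\mathbf t)\,d\mathbf t . \tag{13}$$

It suffices to show that $\mathrm{ad}_b$, acting on a time-ordered nested commutator, inserts $\int dt\,\kappa(t)\,\mathrm{ad}_{y(t)}$ at its time-ordered place, with a factor $-1$ for each letter passed. For length zero this is (12). If the outermost letter is $z(s)$ and the rest is $X$, then (12) and the graded Jacobi identity give

$$\mathrm{ad}_b\,\mathrm{ad}_{z(s)}X=-\mathrm{ad}_{z(s)}\mathrm{ad}_bX+\int_{-\infty}^s\kappa(t)\big(\mathrm{ad}_{y(t)}\mathrm{ad}_{z(s)}+\mathrm{ad}_{z(s)}\mathrm{ad}_{y(t)}\big)X\,dt .$$

Insert the induction hypothesis for $\mathrm{ad}_bX$. Its part with $t<s$ cancels the last term, and what remains is the assertion. This proves (13).

Define $R_{\mathbf w}(\mathbf t)=\langle\Phi,Q_{\mathbf w}(0;\mathbf t)\Psi\rangle$ on $(-\infty,0)^k$, and set it to zero elsewhere. This function is bounded, and it extends continuously to the closure of each ordering region.

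*Step 2: $R_{\mathbf w}$ vanishes for sufficiently padded words.* For $f\in\mathfrak r_\uparrow$,

$$\big\langle\Phi,\ \big[\mathrm{ad}_{b_k}\cdots\mathrm{ad}_{b_1}(a_+(f)-a_-(f))\big]\Psi\big\rangle=0 . \tag{14}$$

To see this, expand the commutators. An incoming spin-up annihilator anticommutes with all the $b_i$ and kills $\Psi$. This removes the terms with $a_-(f)$, and the terms with a spin-up field to the right of $a_+(f)$. The remaining terms vanish by hypothesis.

Choose an open interval $J$ on which $\hat g_\sigma$ has no zero. Take all test functions as in (10), with $\varphi_0,\dots,\varphi_k\in C_c^\infty(J)$. Let $s_i=+1$ if $y_i$ is an annihilator and $s_i=-1$ otherwise. Let $\lambda_\Phi,\lambda_\Psi$ be the two eigenvalues.

Insert (9) and (13) into (14), shift each $t_i$ by $t_0$, and integrate over $t_0$. After conjugating the $\varphi_i$ that belong to creators, we obtain

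$$\int\widehat R_{\mathbf w}(s_1E_1,\dots,s_kE_k)\ \varphi_0\Big(\lambda_\Psi-\lambda_\Phi-\sum_is_iE_i\Big)\prod_i\varphi_i(E_i)\,d\mathbf E=0 .$$

Here $\widehat R_{\mathbf w}(\boldsymbol\zeta)=\int R_{\mathbf w}(\mathbf t)e^{i\boldsymbol\zeta\cdot\mathbf t}\,d\mathbf t$ is a tempered distribution. Thus $\widehat R_{\mathbf w}(s_1E_1,\dots,s_kE_k)$ vanishes on the open set

$$O_{\mathbf w}=\Big\{\mathbf E\in J^k:\ \lambda_\Psi-\lambda_\Phi-\sum_is_iE_i\in J\Big\}.$$

Since $R_{\mathbf w}$ is bounded and supported in an orthant, $\widehat R_{\mathbf w}$ is the boundary value of a function holomorphic in the tube where all $\operatorname{Im}\zeta_i<0$. Such a function is zero if its boundary value vanishes on a nonempty open set [19, Theorem 2-17]. Hence $R_{\mathbf w}=0$ whenever $O_{\mathbf w}\neq\emptyset$.

Prefixing the pair $(d_\downarrow,d_\downarrow^*)$ to a word adds $J-J$, a neighbourhood of $0$, to the range of $\sum_is_iE_i$. So the function $R$ of any word vanishes once enough such pairs have been prefixed.

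*Step 3: removing the padding.* The equation of motion at $t=0$ is

$$\dot d_\downarrow=-i(\epsilon_d+Un_\uparrow)d_\downarrow-ia(g_\downarrow).$$

It gives $\{d_\downarrow(s),d_\uparrow\}=-iUs\,d_\uparrow d_\downarrow+o(s)$ in norm. Since $[d_\downarrow^*,d_\uparrow d_\downarrow]=-d_\uparrow$,

$$\mathrm{ad}_{d_\downarrow^*(s)}\,\mathrm{ad}_{d_\downarrow(s)}\,d_\uparrow=iUs\,d_\uparrow+o(s). \tag{15}$$

Suppose $R_{(d_\downarrow,d_\downarrow^*,\mathbf w)}=0$. Let its first two times be $s_1,s_2$, with $0>s_1>s_2>\max_it_i$. Let both tend to $s$, divide by $s$, and let $s\uparrow0$. By (15), $U R_{\mathbf w}(\mathbf t)=0$.

Since $U\neq0$, downward induction gives $R_{\mathbf w}=0$ for every word, including the empty one. For words consisting only of annihilators, (13) now gives

$$\langle\Phi,a_-(f_k)\cdots a_-(f_1)d_\uparrow\Psi\rangle=0$$

for all $k\ge0$ and all compactly supported $f_i$ of either spin. This is the claim. ∎

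### 7.2 Composing beams

For a unit vector $\xi\in\mathcal F_{\mathfrak r}$ of definite particle number, define a channel on the matrices over $\mathcal H_b$ by

$$T_\xi(\varrho)=\operatorname{tr}_{\mathcal F_{\mathfrak r}}\big[\mathsf S(|\xi\rangle\langle\xi|\otimes\varrho)\mathsf S^*\big],\qquad\mathsf S=W_+^*W_- .$$

Let $\mathcal T$ be the closure of the set of these channels. It is compact and contains the identity $T_\Omega$.

**Lemma 11.** *$\mathcal T$ is closed under composition.*

*Proof.* By continuity it suffices to treat $T_{\xi_2}T_{\xi_1}$, where $\xi_i=C_i\Omega$ and $C_i$ is a polynomial of pure degree $n_i$ in creation operators of compactly supported functions. For large $u$, the vector $\xi_u=\tau_0^u(C_2)C_1\Omega$ has norm one and definite particle number.

Let $(\Phi_j)$ be an orthonormal basis of $\mathcal H_b$. By Lemma 6 we can approximate, first the left expression and then the right one to any accuracy,

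$$\alpha_-(C_1)\Phi_i\approx\sum_j\alpha_+(D_{ji})\Phi_j,\qquad\alpha_-(C_2)\Phi_j\approx\sum_l\alpha_+(D'_{lj})\Phi_l .$$

Here the $D_{ji}$ and $D'_{lj}$ are creation polynomials with compact supports. Let $u\to\infty$ along a sequence on which $e^{iuH}\to1$ on $\mathcal H_b$. By (4), up to an arbitrarily small error,

$$\mathsf S(\xi_u\otimes\Phi_i)\approx\sum_{j,l}\theta^{n_2}(D_{ji})\,\tau_0^u(D'_{lj})\,\Omega\otimes\Phi_l .$$

For large $u$ the two factors create particles in orthogonal subspaces, so inner products of these vectors factorize. Neither $\theta^{n_2}$ nor $\tau_0^u$ changes those inner products. Taking the partial trace shows that $T_{\xi_u}\to T_{\xi_2}T_{\xi_1}$. ∎

### 7.3 Ionization

**The polarized sector.** On the sector $N_\uparrow=0$, the Hamiltonian $H$ is the second quantization of a one-body operator $h$. Let $\mathfrak b$ be the span of the eigenvectors of $h$. The bound states in this sector form the exterior algebra $\Lambda\mathfrak b$.

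In this sector, $a_\pm^*(f)$ with $f\in\mathfrak r_\downarrow$ creates the vector $\lim_{t\to\pm\infty}e^{ith}S_{-t}f$, which is orthogonal to $\mathfrak b$. Let $\mathcal F_\downarrow$ be the Fock space of $\mathfrak r_\downarrow$. Since $W_\pm$ is unitary,

$$W_+(\mathcal F_\downarrow\otimes\Lambda^k\mathfrak b)=W_-(\mathcal F_\downarrow\otimes\Lambda^k\mathfrak b), \tag{16}$$

both sides being the part of the sector with exactly $k$ particles in $\mathfrak b$.

Let $p=|\Omega\rangle\langle\Omega|$ and $\mathcal T_0=\{T\in\mathcal T:T(p)=p\}$. This is a compact semigroup containing the identity. By (16) with $k=0$, it contains every $T_\xi$ with $\xi\in\mathcal F_\downarrow$. Define

$$\mathcal V=\bigcap_{T\in\mathcal T_0}\ker T^*(p)\subset\mathcal H_b .$$

These are the bound states that no channel in $\mathcal T_0$ sends to the vacuum with positive probability. We have $\mathcal V\perp\Omega$.

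The operator $\mathsf S$ commutes with time translations, gauge transformations and spin rotations. So these symmetries preserve $\mathcal T_0$ and $\mathcal V$. By the semigroup property, if $\Psi\in\mathcal V$ and $T\in\mathcal T_0$, then $T(|\Psi\rangle\langle\Psi|)$ is supported in $\mathcal V$. Consequently

$$a_+(f)\alpha_-(C)\Psi\in W_+(\mathcal F_{\mathfrak r}\otimes\mathcal V)\qquad\text{for }\Psi\in\mathcal V,\ f\in\mathfrak r_\uparrow,\ C\in\mathrm{CAR}(\mathfrak r_\downarrow). \tag{17}$$

**Claim: $\mathcal V=0$.** Suppose not. Choose a joint eigenvector $\Psi\in\mathcal V$ of $H$ and $N_\uparrow$ with $N_\uparrow$ minimal. The vector in (17) has one fewer spin-up particle, so it is zero. Lemma 10, applied to every eigenvector $\Phi$, gives $d_\uparrow\Psi=0$. By (11), $N_\uparrow\Psi=0$.

Thus $\mathcal V$ meets the sector $N_\uparrow=0$. In this intersection choose a joint eigenvector $\Psi_0$ of $H$ and $N_\downarrow$ with minimal particle number $n$. Then $n\ge1$ and $\Psi_0\in\Lambda^n\mathfrak b$. Let $S^+$ be the total spin-raising operator, and put $\Psi_1=S^+\Psi_0\in\mathcal V$.

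For $\Psi=\Psi_1$, the vector in (17) has $N_\uparrow=0$. By minimality of $n$, it lies in $\bigoplus_{k\ge n}W_+(\mathcal F_\downarrow\otimes\Lambda^k\mathfrak b)$. By (16) it is orthogonal to $W_-(\mathcal F_{\mathfrak r}\otimes\Lambda^{n-1}\mathfrak b)$. Lemma 10 then gives $d_\uparrow\Psi_1\perp\Lambda^{n-1}\mathfrak b$. But

$$d_\uparrow\Psi_1=[d_\uparrow,S^+]\Psi_0=d_\downarrow\Psi_0\in\Lambda^{n-1}\mathfrak b .$$

So $d_\downarrow\Psi_0=0$, and (11) gives $n=0$. This contradiction proves the claim.

**Conclusion.** Choose $T\in\mathcal T_0$ maximizing $\operatorname{tr}(pT(1))$. For any $T'\in\mathcal T_0$ we have $0\le T'^*(p)\le1$ and $\langle\Omega,T'^*(p)\Omega\rangle=1$. Hence $T'^*(p)=p+F$ with $F\ge0$ and $Fp=0$.

Comparing $T$ with $T'T$ gives $\operatorname{tr}(FT(1))=0$, so $FT(1)=0$. As $T'$ is arbitrary, $(1-p)\operatorname{ran}T(1)\subset\mathcal V=0$. Thus $T$ maps every state to $p$.

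Finally,

$$\operatorname{dist}(W_-(\xi\otimes\Psi),\mathcal L_+)^2=\operatorname{tr}\big[(1-p)T_\xi(|\Psi\rangle\langle\Psi|)\big].$$

Approximating $T$ by channels $T_\xi$ therefore proves (I) for one sign. The operator $-H$ is again an Anderson Hamiltonian with regular contacts and nonzero interaction, with the roles of $W_+$ and $W_-$ exchanged. This gives the other sign. ∎

## 8. Protocols, currents and lattice leads

### Proof of Corollary 4

The free dynamics has a unique $(\beta,\mu)$-KMS state, which is quasi-free. By Araki's perturbation theory [20, §5.4.1], the dynamics perturbed by a self-adjoint element of $\mathcal A$ also has a unique KMS state, and it is normal with respect to the free one. Partitioned initial states are admissible as well. It remains to check that switching on the bias preserves admissibility.

For regular contacts, the free equilibrium density on lead $j$ is $(1+e^{\beta(h_j-v_j-\mu)})^{-1}$. This defines $\omega$ with $\mu_j=\mu+v_j$. In the interaction picture, the evolution during switching is an inner automorphism composed with a free evolution that preserves $\omega$. So the state after switching is $\pi$-normal.

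For wide-band leads, the evolution during switching acts on $\mathrm{CAR}(\mathfrak r_+)$ by a shift and a constant phase in each lead. It therefore preserves normality there. Afterwards, multiplication by $e^{-iv_jx}$ removes the bias from the Hamiltonian, fixes the sample, and replaces $\mu$ by $\mu+v_j$.

In both cases Theorem 1(b) applies. At zero bias the interacting KMS state is admissible and invariant, so it equals $\omega_+$.

For the current, fix a spin and drop its index. Let $g_j$ be the component of $g_\sigma$ in lead $j$. The current operator is $i(a^*(g_j)d-d^*a(g_j))\in\mathcal A$, with limiting expectation $2\operatorname{Im}\omega_+(d^*a(g_j))$.

Wick's theorem gives $\omega(Xa(f))=\omega(\{X,a(\rho f)\})$ for $X\in\mathcal R$, and this extends to $\pi(\mathcal R)''$. Taking $X=\gamma(d^*)$ yields

$$\omega_+(d^*a_-(g_j))=\omega_+(\{d^*,a_-(\rho g_j)\}).$$

The functions $k_{g_j}$ and $k_{\rho g_j}$ are the Fourier transforms of $p_j$ and $f_jp_j$. These lie in $H^1$, so both transforms are integrable. Using (9) twice,

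$$\omega_+(d^*a(g_j))=i\int_{-\infty}^0\Big(k_{\rho g_j}(t)\,\omega_+(\{d^*,d(t)\})-k_{g_j}(t)\,\omega_+(d^*d(t))\Big)dt .$$

The integrand at $-t$ is the complex conjugate of the integrand at $t$. So twice the imaginary part of this expression is the integral of the same integrand over $\mathbb R$. The densities $A_\sigma$ and $A_\sigma^<$ exist by Theorem 1(c), since $\omega_+(d)=0$. Fourier inversion gives the stated formula. ∎

### Lattice leads

Take nearest-neighbour hopping of unit strength on $\mathbb N\times\mathbb Z^{D-1}$, with $D\ge3$, and let $\chi$ be a surface site. Fix $1<s<5/4$.

The spectral density $p$ is the convolution of one semicircle law and $D-1$ arcsine laws. It is therefore positive on $(-2D,2D)$. Its Fourier transform is given by Bessel functions:

$$t^{-1}J_1(2t)J_0(2t)^{D-1}=O(|t|^{-5/2}).$$

So $p\in H^s$, and hence $\sqrt p\in H^s_{\rm loc}$ in the open band.

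At the edges, use that $p$ is the push-forward of a multiple of $\sin^2k_1\,dk$ under $k\mapsto-2\sum_i\cos k_i$. Substitute $y_i=2\sin(k_i/2)$. The distance to the lower edge becomes $e=|y|^2$, and the measure becomes $y_1^2F(y_1^2,\dots,y_D^2)\,dy$, with $F$ smooth and positive near $0$.

Polar coordinates give $p=e_+^{D/2}b(e)$ with $b$ smooth and positive. Since $e_+^{D/4}\in H^s_{\rm loc}$ for $s<D/4+1/2$, we get $\sqrt p\in H^s$ near the lower edge. The upper edge is symmetric, so the contact is regular.

On the one-dimensional chain, the two-site contact $\delta_0-\frac13\delta_2$ has $\sqrt p\propto(4-E^2)_+^{5/4}$ and is regular. The single-site contact has $\sqrt p\propto(4-E^2)_+^{1/4}$ and is not.

## References

1. H. D. Cornean, C. Gianesello, V. Zagrebnov, *A partition-free approach to transient and steady-state charge currents*, arXiv:1005.3914.
2. D. D. Botvich, V. A. Malyshev, *Unitary equivalence of temperature dynamics for ideal and locally perturbed Fermi-gas*, Commun. Math. Phys. 91 (1983).
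3. J. Fröhlich, M. Merkli, D. Ueltschi, *Dissipative transport: thermal contacts and tunnelling junctions*, arXiv:math-ph/0212062.
4. V. Jakšić, Y. Ogata, C.-A. Pillet, *The Green–Kubo formula for locally interacting fermionic open systems*, Ann. Henri Poincaré 8 (2007).
5. H. D. Cornean, V. Moldoveanu, C.-A. Pillet, *On the steady state correlation functions of open interacting systems*, arXiv:1305.4410; see also arXiv:1104.5399.
6. V. Jakšić, C.-A. Pillet, *Non-equilibrium steady states of finite quantum systems coupled to thermal reservoirs*, Commun. Math. Phys. 226 (2002).
7. M. Merkli, M. Mück, I. M. Sigal, *Theory of non-equilibrium stationary states as a theory of resonances*, Ann. Henri Poincaré 8 (2007).
8. H. D. Cornean, G. Marcelli, *On the self-consistent Landauer–Büttiker formalism*, arXiv:2309.01564.
9. E. Khosravi et al., *Correlation effects in bistability at the nanoscale: steady state and beyond*, arXiv:1112.2871.
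10. D. Ruelle, *Natural nonequilibrium states in quantum statistical mechanics*, J. Stat. Phys. 98 (2000).
11. B. Kümmerer, H. Maassen, *A scattering theory for Markov chains*, Infin. Dimens. Anal. Quantum Probab. Relat. Top. 3 (2000).
12. R. Gohm, F. Haag, B. Kümmerer, *Universal preparability of states and asymptotic completeness*, arXiv:1605.00315.
13. S. Goldstein, J. L. Lebowitz, K. Ravishankar, *Ergodic properties of a system in contact with a heat bath: a one dimensional model*, Commun. Math. Phys. 85 (1982).
14. J. Dereziński, C. Gérard, *Asymptotic completeness in quantum field theory. Massive Pauli–Fierz Hamiltonians*, Rev. Math. Phys. 11 (1999).
15. V. Glaser, H. Lehmann, W. Zimmermann, *Field operators and retarded functions*, Nuovo Cimento 6 (1957).
16. S. Aks, *Proof that scattering implies production in quantum field theory*, J. Math. Phys. 6 (1965).
17. Y. Meir, N. S. Wingreen, *Landauer formula for the current through an interacting electron region*, Phys. Rev. Lett. 68 (1992).
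18. J. Dereziński, *Introduction to representations of the canonical commutation and anticommutation relations*, arXiv:math-ph/0511030.
19. R. F. Streater, A. S. Wightman, *PCT, Spin and Statistics, and All That*, Benjamin, 1964.
20. O. Bratteli, D. W. Robinson, *Operator Algebras and Quantum Statistical Mechanics 2*, 2nd ed., Springer, 1997.
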